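\documentclass[a4paper,11pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{geometry}

\title[Rolle's property and the Shapiro conjecture]{On Rolle's property and the Shapiro conjecture over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PL}{\mathbb{P}^1}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Ktr}{K^{\mathrm{tr}}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\begin{abstract}
\noindent We say that a field $K$ has Rolle's property if the derivative of every polynomial which splits over $K$ splits over $K$ as well. Kaplansky asked which fields have this property. We prove that they are the algebraically closed fields, the intersections of real closed fields, $\F_2$ and $\F_4$. We also determine the fields over which the conjecture of B. and M. Shapiro holds: every separable rational function with $K$-rational ramification points is defined over $K$, up to an automorphism of the target, if and only if $K$ is algebraically closed or an intersection of real closed fields.
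\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a field of any characteristic, with a fixed algebraic closure $\Kb$. A polynomial in $K[x]$ \emph{splits} over $K$ if it is zero or all its roots lie in $K$. We write $\Ktr$ for the intersection of all the real closed fields $F$ with $K\subset F\subset\Kb$. If there are no such fields, that is, if $K$ is not formally real, we put $\Ktr=\Kb$. Thus $K=\Ktr$ means that $K$ is algebraically closed or is an intersection of real closed fields. For instance, $\Q^{\mathrm{tr}}$ is the field of totally real algebraic numbers.

By Rolle's theorem, if a real polynomial has only real roots, so does its derivative. This statement does not mention the ordering, and therefore makes sense over every field.

\begin{Def}
The field $K$ has \emph{Rolle's property}, or property (R), if for every $P\in K[x]$ which splits over $K$ the derivative $P'$ splits over $K$.
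\end{Def}

In \cite{Kap} Kaplansky asked for a characterization of these fields. Algebraically closed fields and real closed fields have property (R), and it passes to intersections. The question was studied by Craven and Csordas \cite{CC} and later by Craven \cite{Cr}. The first of these papers settles the case of finite fields; a short proof was given by Ballantine and Roberts \cite{BR}.

\begin{Prop}[\cite{CC}]\label{finite}
The only finite fields with property {\rm (R)} are $\F_2$ and $\F_4$.
\end{Prop}

To our knowledge, the infinite fields with property (R) have not been determined in any characteristic. We give a complete answer to Kaplansky's question: there are no examples besides those just mentioned.

\begin{Thm}\label{rolle}
For a field $K$ the following are equivalent:
\begin{itemize}
\item[a)] $K$ has property {\rm (R)};
\item[b)] $K$ is algebraically closed, or an intersection of real closed fields, or one of the fields $\F_2$, $\F_4$.
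\end{itemize}
\end{Thm}

The theorem says that taking critical points of split polynomials is as powerful an operation as the orderings of the field allow.

\begin{Cor}\label{closure}
Let $K_0=K$ be a field other than $\F_2$ and $\F_4$. Let $K_{i+1}$ be obtained from $K_i$ by adjoining the roots of all the nonzero derivatives of polynomials which split over $K_i$. Then $\bigcup_i K_i=\Ktr$.
\end{Cor}

A second reality theorem goes in the opposite direction, from the critical points to the function. Let $\Phi=A/B$ be a rational function, with $A,B\in\Kb[x]$ coprime. It is \emph{separable} if the Wronskian $A'B-AB'$ is nonzero, and then the roots of the Wronskian are its ramification points other than $\infty$. Two rational functions $\Phi,\Psi$ are \emph{equivalent} if $\Psi=\sigma\circ\Phi$ for some $\sigma\in\mathrm{PGL}(2,\Kb)$. Equivalent functions have the same ramification points.

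\begin{Def}
The field $K$ has the \emph{Shapiro property}, or property (S), if every separable $\Phi\in\Kb(x)$ whose ramification points all lie in $\PL(K)$ is equivalent to an element of $K(x)$.
\end{Def}

Eremenko and Gabrielov \cite{EG} proved that $\R$ has property (S). This is the two-dimensional case of a conjecture of B. and M. Shapiro, which was then proved in general by Mukhin, Tarasov and Varchenko:

\medskip
\noindent\textbf{Theorem 1.1 in \cite{MTV}.} \emph{Let $V\subset\C[x]$ be a finite-dimensional subspace. If the Wronskian of a basis of $V$ has only real roots, then $V$ has a basis in $\R[x]$.}
\medskip

Faber and Thompson \cite{FT} considered the analogous statement for cubic rational functions over other fields, and showed that it fails over $\Q_p$ for every $p$. Our second theorem describes all the fields over which it holds in every degree.

\begin{Thm}\label{shapiro}
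For a field $K$ the following are equivalent:
\begin{itemize}
\item[a)] $K$ has property {\rm (S)};
\item[b)] every finite-dimensional subspace of $\Kb[x]$ whose Wronskian is nonzero and has all its roots in $K$ has a basis in $K[x]$;
\item[c)] $K$ is algebraically closed or an intersection of real closed fields.
\end{itemize}
In particular, properties {\rm (R)} and {\rm (S)} are equivalent in characteristic zero.
\end{Thm}

Here c) $\Rightarrow$ b) is a formal consequence of \cite{MTV}; the new implication is a) $\Rightarrow$ c). Neither property can be tested in bounded degree (Proposition \ref{bounded}). For example, the maximal solvable extension of $\Q$ satisfies (R) up to degree $5$, but not in degree $16$.

Two earlier characterizations should be compared with ours. Brown, Craven and Pelling \cite{BCP} described, in terms of henselian valuations, the ordered fields in which the derivative of \emph{every} polynomial has a root between any two roots of that polynomial. Their condition is much stronger than (R): it fails for $\Q^{\mathrm{tr}}$, as the polynomial $x^4-x$ shows. Waterhouse \cite{Wa} proved that every symmetric matrix over $K$ is orthogonally diagonalizable over $K$ if and only if $K$ is an intersection of real closed fields. Together with Theorem \ref{rolle}, this shows that for a formally real field Rolle's property is equivalent to the spectral theorem.

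The proof of Theorem \ref{rolle} is by induction on the degree. Given an element $\theta$ of degree $n$, we look for a polynomial $P$ whose factors have degree less than $n$, with $P'(\theta)=0$ and $P'\neq0$. In characteristic zero the difficulty is that the factors must have real roots for all the orderings of $K$ at once. We achieve this with an identity for Laguerre's polar derivatives (Lemma \ref{identity}). In positive characteristic the difficulty is to keep $P'$ from vanishing identically, and we use different constructions.

Finally we give two applications. The first shows that, over $\Q$, total reality is the only restriction on fields of definition. For a nonconstant $\Phi\in\Kb(x)$ we denote by $K(\Phi)$ the smallest extension of $K$ over which a function equivalent to $\Phi$ is defined (see Remark \ref{pencil}).

\begin{Cor}\label{numberfields}
A number field is equal to $\Q(\Phi)$, for some rational function $\Phi$ with all its ramification points in $\PL(\Q)$, if and only if it is totally real.
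\end{Cor}

The second concerns the multiplier sequences studied in \cite{CC}. A sequence $(\gamma_i)_{i\geq0}$ is a \emph{multiplier sequence for $K$} if $\sum\gamma_ia_ix^i$ splits over $K$ whenever $\sum a_ix^i$ does.

\begin{Cor}\label{multipliers}
Let $K$ have characteristic zero. If $0,1,2,\dots$ is a multiplier sequence for $K$, then so is every sequence of rational numbers which is a multiplier sequence for $\R$.
\end{Cor}

\section{Proof of main results}

We use the following standard facts about real fields (see \cite{BCR}). Every ordering of $K$ is induced by a real closed field $F$ with $K\subset F\subset \Kb$, and then $\Kb=F(\sqrt{-1})$. In characteristic zero, an element which is positive for all the orderings is a sum of squares; this includes the case where there are no orderings. By Tarski's principle, a first-order statement about fields which is true for $\R$ is true for every real closed field.

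\begin{Lemma}\label{tr}
The extension $\Ktr/K$ is normal, and $\Ktr$ has property {\rm (R)}.
\end{Lemma}
\begin{proof}
Both claims are clear if $\Ktr=\Kb$. Otherwise, the automorphisms of $\Kb$ over $K$ permute the real closed fields between $K$ and $\Kb$, so they preserve $\Ktr$. If $P$ splits over $\Ktr$, then by Rolle's theorem $P'$ splits over each of these fields, hence over their intersection.
\end{proof}

We start with characteristic zero. For a polynomial $f$ of degree $n$ and a scalar $z$, the \emph{polar derivative} of $f$ at $z$ is
\begin{equation}\label{polar}
f_z(x)=nf(x)-(x-z)f'(x).
\end{equation}
It has degree at most $n-1$. The next lemma is a form of a classical theorem of Laguerre (see \cite{RS}).

\begin{Lemma}\label{laguerre}
Let $F$ be a field with property {\rm (R)}. If a nonconstant $f$ splits over $F$ and $z\in F$, then $f_z$ splits over $F$.
\end{Lemma}
\begin{proof}
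After a translation we may take $z=0$, and we may assume $f_0\neq 0$. The polynomial $g(y)=y^nf(1/y)$ splits over $F$, and $g'(y)=y^{n-1}f_0(1/y)$. The nonzero roots of $f_0$ are therefore inverses of roots of $g'$, and so lie in $F$.
\end{proof}

The main step in characteristic zero is the following identity.

\begin{Lemma}\label{identity}
Let $K$ have characteristic zero and let $f\in K[x]$ be monic, of degree $n\geq2$ and without multiple roots. Let $z_1,\dots,z_{n-1}$ be the roots of $f'$, listed with multiplicity, and put
$$P=f_{z_1}f_{z_2}\cdots f_{z_{n-1}}.$$
Then every root of $f$ is a root of $P'$. If the $z_j$ are not all equal, then $P'\neq0$.
\end{Lemma}
\begin{proof}
Let $\theta$ be a root of $f$ and $z$ a root of $f'$. Then $f'(\theta)\neq0$ and $\theta\neq z$. From \eqref{polar} we get
$$f_z(\theta)=-(\theta-z)f'(\theta)\neq0,\qquad (f_z)'(\theta)=(n-1)f'(\theta)-(\theta-z)f''(\theta),$$
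and hence
$$\frac{(f_z)'(\theta)}{f_z(\theta)}=\frac{f''(\theta)}{f'(\theta)}-\frac{n-1}{\theta-z}.$$
Since $f''/f'=\sum_j 1/(x-z_j)$, summing over $z=z_1,\dots,z_{n-1}$ gives
$$\frac{P'(\theta)}{P(\theta)}=(n-1)\left(\frac{f''(\theta)}{f'(\theta)}-\sum_{j=1}^{n-1}\frac1{\theta-z_j}\right)=0.$$

We have seen that no factor $f_{z_j}$ is zero. If $f=x^n+ax^{n-1}+\cdots$, the coefficient of $x^{n-1}$ in $f_z$ is $a+nz$, which vanishes for only one value of $z$. So if the $z_j$ are not all equal, then $P$ is not constant.
\end{proof}

For $n=2$ the polynomial $P$ is constant, so quadratic extensions need a separate argument. The following observation is well known.

\begin{Lemma}\label{pyth}
Let $K$ be a field of characteristic zero with property {\rm (R)}. Then every sum of squares in $K$ is a square.
\end{Lemma}
\begin{proof}
For $u,v\in K$, the derivative of $(x-2u)(x+u-3v)(x+u+3v)$ is $3(x^2-u^2-3v^2)$. Thus $u^2+3v^2$ is always a square. Taking $u=0$ and $v=1$ we see that $3$ is a square. Therefore every sum of two squares is a square, and the claim follows by induction.
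\end{proof}

In characteristic $p$, Lemma \ref{identity} is not enough: if $p$ divides $n$, then $f_z$ is just $-(x-z)f'$. For odd $p$ we replace it with a consequence of the residue theorem.

\begin{Lemma}\label{duality}
Let $f\in K[x]$ be irreducible and separable of degree $n\geq2$, and let $\theta$ be a root of $f$. For every nonzero $A\in K[x]$ of degree less than $n$ there is a nonzero $B\in K[x]$ of degree less than $n$ such that
\begin{equation}\label{dual}
\frac{A'(\theta)}{A(\theta)}+\frac{B'(\theta)}{B(\theta)}=\frac{f''(\theta)}{f'(\theta)}.
\end{equation}
\end{Lemma}
\begin{proof}
Let $L=K(\theta)$, and let $V$ be the space of polynomials in $K[x]$ of degree less than $n$. No nonzero element of $V$ vanishes at $\theta$. Put
$$u=\frac{f''(\theta)}{f'(\theta)}-\frac{A'(\theta)}{A(\theta)},$$
and consider the $K$-linear map
$$T\colon V\to L,\qquad T(B)=B'(\theta)-uB(\theta).$$
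We must show that $T$ is not injective. As $V$ and $L$ both have dimension $n$, it suffices to show that $T$ is not surjective.

Let $B\in V$. Since $\deg(AB)\leq 2n-2$, the differential $AB\,dx/f^2$ has no pole at infinity. Its residue at $\theta$ is
$$\frac{(AB)'(\theta)f'(\theta)-(AB)(\theta)f''(\theta)}{f'(\theta)^3}=\frac{A(\theta)}{f'(\theta)^2}\,T(B),$$
and its residues at the other roots of $f$ are the conjugates of this element. The residues add up to zero, so
$$\Tr_{L/K}\left(\frac{A(\theta)}{f'(\theta)^2}\,T(B)\right)=0\qquad\text{for all }B\in V.$$
Since $L/K$ is separable and $A(\theta)\neq0$, the image of $T$ lies in a hyperplane of $L$.
\end{proof}

In characteristic $2$ we have $f''=0$, and \eqref{dual} has the useless solution $B=A$. Here we use roots of unity instead.

\begin{Lemma}\label{two}
Let $K$ have characteristic $2$, let $n\geq3$, and put $k=\lceil n/2\rceil$ and $N=2k+1$. Let $g\in K[x]$ have degree $n$, and suppose that the coefficient of $x^{n-k}$ in $g$ is zero. Then there is $C\in K[x]$ of degree $n-1$ such that the polynomial
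$$P=\begin{cases}(x^N-1)\,C&\text{if $n$ is odd,}\\ x(x^N-1)\,C&\text{if $n$ is even}\end{cases}$$
satisfies $P'=g^2$.
\end{Lemma}
\begin{proof}
Let $Q$ be the remainder of $x^{k+1}g$ on division by $x^N-1$, and put $P=Q^2+xg^2$. Then $P'=g^2$. Moreover $Q^2\equiv x^{N+1}g^2\equiv xg^2$ modulo $x^N-1$, so $x^N-1$ divides $P$.

Since $\deg g<N$, the coefficients of $Q$ are those of $g$, shifted cyclically by $k+1$ places modulo $N$. By hypothesis, the coefficient of $x^j$ in $Q$ is thus zero for $j\equiv n+1\pmod N$. If $n$ is odd, then $N=n+2$, and this says that $\deg Q\leq n$. If $n$ is even, then $N=n+1$, so that $\deg Q\leq n$ automatically, and we obtain $Q(0)=0$, whence $P(0)=0$.

In both cases $P$ has degree $2n+1$ and is divisible by the factor in the statement, which has degree $n+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rolle}]
b) $\Rightarrow$ a). If $K=\Ktr$, apply Lemma \ref{tr}. If $K$ is $\F_2$ or $\F_4$, a nonzero split polynomial can be written as $P=S^2A$, where $S$ and $A$ split and $A$ has no multiple roots. Then $\deg A\leq4$, so $A'=\alpha x^2+\beta$ for some $\alpha,\beta\in K$. As $K$ is perfect, $A'$ splits, and so does $P'=S^2A'$.

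a) $\Rightarrow$ b). Suppose that $K$ has property (R) and is different from $\Ktr$, $\F_2$ and $\F_4$. Choose $\theta\in\Ktr\setminus K$ of smallest possible degree $n\geq2$ over $K$, and let $f$ be its minimal polynomial. By Lemma \ref{tr}, $f$ splits over $\Ktr$. By the choice of $n$:
\begin{itemize}
\item[$(*)$] every polynomial in $K[x]$ of degree less than $n$ which splits over $\Ktr$ splits over $K$.
\end{itemize}
In positive characteristic $\Ktr=\Kb$, so $(*)$ applies to all polynomials of degree less than $n$. We reach a contradiction in each of the following cases.

\smallskip
\emph{Case 1: $K$ has characteristic zero.} If $n=2$, then $K(\theta)=K(\sqrt a)$ for some $a\in K$. Since $\sqrt a\in\Ktr$, the element $a$ is positive for every ordering of $K$. It is then a sum of squares, hence a square by Lemma \ref{pyth}, which is impossible. So $n\geq3$.

We may assume that the roots of $f'$ are not all equal. Indeed, otherwise $f=(x-z)^n-a$ with $z,a\in K$, and $a\neq0,1$ because $f$ is irreducible. Replace $\theta$ with $1/(\theta-z-1)$. The new minimal polynomial is a scalar multiple of $(x+1)^n-ax^n$, and its derivative has the $n-1\geq2$ distinct roots $1/(b-1)$, where $b^{n-1}=a$.

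By Lemma \ref{tr}, $f'$ splits over $\Ktr$, so its roots $z_1,\dots,z_{n-1}$ lie in $K$ by $(*)$. Each $f_{z_j}$ therefore belongs to $K[x]$. It has degree less than $n$, and it splits over $\Ktr$ by Lemma \ref{laguerre}. Using $(*)$ again, we find that $P=\prod_jf_{z_j}$ splits over $K$. By Lemma \ref{identity}, $P'\neq0$ and $P'(\theta)=0$. Property (R) now gives $\theta\in K$, a contradiction.

\smallskip
\emph{Case 2: $K$ has characteristic $p>0$ and $f$ is inseparable.} Then $f(x)=h(x^p)$, where $h$ is irreducible of degree less than $n$. By $(*)$, $h$ is linear, so $f=x^p-a$ and $n=p$. The polynomial
$$P=x^{p+1}+(a-1)x^p-ax$$
is the product of $x(x-1)$ and a polynomial of degree $n-1$, so it splits over $K$. But $P'=f$ does not.

\smallskip
\emph{Case 3: $K$ has characteristic $p\geq3$ and $f$ is separable.} Choose distinct elements $a_1,\dots,a_{n-1}$ of $K$ which are not roots of $f'$. This is possible if $K$ is infinite, and also if $K$ is finite, since then $n=2$. Let $A=\prod_i(x-a_i)$, take $B$ as in Lemma \ref{duality}, and put
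$$P=AB\,(f')^{p-1}.$$
By $(*)$, $P$ splits over $K$, and \eqref{dual} gives $P'(\theta)=0$. If $P'$ were zero, the multiplicity of every root of $P$ would be divisible by $p$. Each $a_i$ would then be a root of $B$ of multiplicity at least $p-1$, and we would have
$$n-1\geq\deg B\geq(p-1)(n-1),$$
which is false. Hence $P'\neq0$, and (R) gives $\theta\in K$.

\smallskip
\emph{Case 4: $K$ has characteristic $2$, $f$ is separable and $n=2$.} There is $c\in K$ such that $y^2+y+c$ has no root in $K$. Since $K$ is not $\F_2$ or $\F_4$, we can choose $t\in K$ with $t^4\neq t$. Then $b=t^2+t$ and $a=t^2+t+1$ are both nonzero, and
$$x(x+1)(x+t)(x+t+1)=x^4+ax^2+bx.$$
Thus $P=(x+a^2c/b)(x^4+ax^2+bx)$ splits over $K$. Its derivative is $x^4+ax^2+a^2c$, which by (R) has a root $\xi\in K$. But then $\xi^2/a$ is a root of $y^2+y+c$.

\smallskip
\emph{Case 5: $K$ has characteristic $2$ and $n\geq3$.} Let $k$ and $N$ be as in Lemma \ref{two}, and note that $1\leq k<n$. We have
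$$x^N-1=(x-1)\,x^k\,\psi(x+1/x)$$
for some $\psi\in\F_2[y]$ of degree $k$. By $(*)$, both $\psi$ and all quadratic polynomials split over $K$. Hence $x^N-1$ splits over $K$.

For $u,v\in K$, consider the characteristic polynomial of multiplication by $u\theta+v\theta^2$ on $K(\theta)$. Its coefficient of $x^{n-k}$ is a binary form of degree $k$ in $u,v$, possibly zero. By $(*)$ this form vanishes at some $(u,v)\neq(0,0)$ in $K^2$. The corresponding element $\eta=u\theta+v\theta^2$ is not in $K$, because $1,\theta,\theta^2$ are linearly independent. By the minimality of $n$ it has degree $n$, so its minimal polynomial $g$ equals its characteristic polynomial. Thus Lemma \ref{two} applies to $g$. The resulting polynomial $P$ splits over $K$, since $\deg C<n$. But $P'=g^2$ does not, and this last contradiction completes the proof.
\end{proof}

\begin{Rem}
In characteristic zero, property (R) of $K$ was used only for cubics and for one polynomial of degree at most $(n-1)^2$. So if $n\geq3$ and (R) holds for the polynomials of degree at most $(n-1)^2$, then every element of $\Ktr$ of degree at most $n$ over $K$ lies in $K$.
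\end{Rem}

\begin{proof}[Proof of Corollary \ref{closure}]
Let $M=\bigcup_iK_i$. By Lemma \ref{tr}, $M\subset\Ktr$. By construction $M$ has property (R), and it is not $\F_2$ or $\F_4$. Theorem \ref{rolle} gives $M=M^{\mathrm{tr}}\supset\Ktr$.
\end{proof}

We now turn to rational functions.

\begin{Rem}\label{pencil}
A finite-dimensional subspace $V\subset\Kb[x]$ has a unique \emph{reduced basis}: its elements are monic of distinct degrees, and the leading monomial of each one does not occur in the others. By Gaussian elimination, $V$ has a basis over a subfield $F$ if and only if the reduced basis lies in $F[x]$.

To a nonconstant $\Phi=A/B$, with $A,B$ coprime, we attach the plane $V_\Phi$ spanned by $A$ and $B$. Two functions are equivalent exactly when they have the same plane. So the field $K(\Phi)$ of the introduction exists, and is generated over $K$ by the coefficients of the reduced basis of $V_\Phi$.
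\end{Rem}

The link between (R) and (S) is the next lemma. It is the simplest case of the known correspondence between planes of polynomials with given Wronskian and solutions of the Bethe equations (see \cite{SV}).

\begin{Lemma}\label{link}
Let $K$ have characteristic zero, let $P\in K[x]$ be nonconstant and split over $K$, and let $\theta\notin K$ be a root of $P'$. Then there is a rational function $\Phi$ of degree $\deg P$, with all its ramification points in $\PL(K)$, such that $K(\Phi)=K(\theta)$.
\end{Lemma}
\begin{proof}
We have $\deg P\geq2$ and $P(\theta)\neq0$. Since $P'(\theta)=0$, we can write
$$P=P(\theta)+(x-\theta)^2G'$$
with $G\in K(\theta)[x]$ of degree $\deg P-1$. The polynomials
$$A=(x-\theta)G-P(\theta),\qquad B=x-\theta$$
are coprime and satisfy $A'B-AB'=P$. So $\Phi=A/B$ has degree $\deg P$, and it is unramified away from $\infty$ and the roots of $P$. Clearly $K(\Phi)\subset K(\theta)$. Since $\deg A\geq2$, the polynomial $B$ belongs to the reduced basis of $V_\Phi$, whence $\theta\in K(\Phi)$.
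\end{proof}

\begin{proof}[Proof of Theorem \ref{shapiro}]
c) $\Rightarrow$ b). We may assume that $K$ is an intersection of real closed fields $F\subset\Kb$. Once the dimension and a bound on the degrees are fixed, the theorem of \cite{MTV} quoted in the introduction is a first-order statement about $\R$. It therefore holds for each $F$, with $\Kb$ in place of $\C$. So if $V$ is as in b), its reduced basis lies in $F[x]$ for all $F$, hence in $K[x]$.

b) $\Rightarrow$ a). Apply b) to the plane $V_\Phi$.

a) $\Rightarrow$ c). In characteristic zero, Lemma \ref{link} shows that $K$ has property (R), and we conclude by Theorem \ref{rolle}. In characteristic $p>0$, take any nonzero $\theta\in\Kb$. The function $\Phi=x^p+\theta x$ is separable and is ramified only at $\infty$. The reduced basis of $V_\Phi$ is $1,\ x^p+\theta x$, so (S) gives $\theta\in K$. Thus $K=\Kb$.
\end{proof}

\section{Some examples}

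We first write out the constructions of the previous section in small degrees.

\begin{Ex}
Let $f=x^3-3x+1$, the minimal polynomial of $2\cos(2\pi/9)$. The roots of $f'$ are $\pm1$, and
$$f_1=3x(x-2),\qquad f_{-1}=-3(x^2+2x-2).$$
Up to a constant, their product is $P=x^4-6x^2+4x$, and indeed $P'=4f$. By Lemma \ref{link} there is a rational function $\Phi$ of degree $4$, ramified only at $0$, $2$, $-1\pm\sqrt3$ and $\infty$, which is not equivalent to any function with constructible coefficients.
\end{Ex}

\begin{Ex}
Let $f=x^5-5x+a$, with $a=5/2$. It is irreducible over $\Q$ by Eisenstein's criterion at $5$, and it has exactly three real roots, so its Galois group is $S_5$. The roots of $f'$ are the fourth roots of unity, and $f_z=5\bigl(a-4x+z(x^4-1)\bigr)$. Up to a constant, Lemma \ref{identity} gives
$$P=(a-4x)^4-(x^4-1)^4,\qquad P'=-16\bigl((a-4x)^3+(x^5-x)^3\bigr),$$
and one sees directly that $f$ divides $P'$. Being a product of quartics over $\Q(\sqrt{-1})$, the polynomial $P$ splits over the maximal solvable extension of $\Q$. Its derivative does not.
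\end{Ex}

\begin{Ex}
In characteristic $2$, Lemma \ref{two} for $g=x^3+ax^2+b$ is the identity
$$\frac{d}{dx}\Bigl((x^5+1)(x^2+b^2x+a^2)\Bigr)=(x^3+ax^2+b)^2.$$
\end{Ex}

The next proposition shows that our two theorems need hypotheses in arbitrarily large degrees.

\begin{Prop}\label{bounded}
For every $d\geq1$ there is a field $K\subset\overline{\Q}$ which has neither property {\rm (R)} nor property {\rm (S)}, although it satisfies both conditions for polynomials and rational functions of degree at most $d$.
\end{Prop}
\begin{proof}
Let $K$ be the union of all the number fields which can be reached from $\Q$ by a finite tower of extensions of degree at most $4^d$. The compositum of two such fields is again of this kind, so $K$ is a field. Every polynomial in $K[x]$ of degree at most $4^d$ splits over $K$. In particular (R) holds up to degree $d$.

There are at most $\frac1e\binom{2e-2}{e-1}\leq 4^e$ equivalence classes of rational functions of degree $e$ with a given Wronskian, taken up to a scalar (see \cite{Go,EG}). If $\Phi$ has degree $e\leq d$ and its ramification points lie in $\PL(K)$, then all its conjugates over $K$ have the same Wronskian up to a scalar. Hence $[K(\Phi):K]\leq4^d$, so that $K(\Phi)=K$.

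On the other hand, $K$ contains $\sqrt{-1}$, and it contains no root of $x^\ell-2$ for a prime $\ell>4^d$. Thus $K\neq\Ktr$, and Theorems \ref{rolle} and \ref{shapiro} apply.
\end{proof}

\section{Applications to totally real fields and multiplier sequences}

By Corollary \ref{closure}, every totally real number is obtained from $\Q$ by repeatedly taking critical points of split polynomials. Over $\Q$ a single step is enough, by an elementary convexity argument which may well be known. This argument uses the finite dimension of a number field over $\Q$, so it cannot replace Lemma \ref{identity} for general fields.

\begin{proof}[Proof of Corollary \ref{numberfields}]
By Theorem \ref{shapiro} the field $\Q^{\mathrm{tr}}$ has property (S). So $\Q(\Phi)$ is totally real whenever the ramification points of $\Phi$ lie in $\PL(\Q)$.

Conversely, let $L=\Q(\theta)$ be totally real of degree $n$; we may assume $n\geq2$. Let $\theta_1,\dots,\theta_n$ be the conjugates of $\theta$. Under the identification $L\otimes_\Q\R=\R^n$, the element $1/(\theta-z)$, with $z\in\Q$, becomes
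$$v(z)=\left(\frac1{\theta_1-z},\dots,\frac1{\theta_n-z}\right).$$
As $z$ tends to $\theta_i$ from the left or from the right, $|\theta_i-z|\,v(z)$ tends to the $i$-th coordinate vector or to its negative. The convex cone generated by the $v(z)$ is therefore dense in $\R^n$, and so is the whole of $\R^n$. In particular it contains $-v(0)$. We obtain a relation
$$\sum_{j=1}^rm_jv(z_j)=0,$$
where $r\geq1$, the $z_j$ are distinct rational numbers and the $m_j$ are positive real numbers. In a basis of $L$ over $\Q$, this is a homogeneous linear system in the $m_j$ with rational coefficients. Its rational solutions are dense in its real solutions, so we may take the $m_j$ to be positive integers. Then $P=\prod_j(x-z_j)^{m_j}$ satisfies $P'(\theta)=0$, and Lemma \ref{link} provides the required $\Phi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{multipliers}]
The sequence $0,1,2,\dots$ acts as $P\mapsto xP'$, so the hypothesis says that $K$ has property (R). By Theorem \ref{rolle}, $K=\Ktr$, and we may assume that $K$ is not algebraically closed. Let $(\gamma_i)$ be a sequence of rational numbers which is a multiplier sequence for $\R$. For polynomials of a fixed degree this is a first-order statement, so $(\gamma_i)$ is a multiplier sequence for every real closed field. If $\sum a_ix^i$ splits over $K$, then $\sum\gamma_ia_ix^i$ splits over every real closed field between $K$ and $\Kb$, and hence over their intersection $K$.
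\end{proof}

The same proof applies to any linear operator on $\Q[x]$ whose extension to $\R[x]$ preserves splitting, such as $P\mapsto P+P'$.

\end{document}
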